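\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Mg}{\overline{\mathcal{M}}_g}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathrm{H}}
\renewcommand{\O}{\mathcal{O}}

\begin{document}
\title[Second Hilbert points of canonical curves]{Stability of second Hilbert points of canonical curves: the classification in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth canonical curves of sufficiently large genus $g$ have a stable or semistable second Hilbert point. Semistability fails exactly for double covers of a curve of genus $h<g/5$, and for triple covers of a curve of genus $h$ with Maroni invariant greater than $9h$. Trigonal curves of Maroni invariant $0$ are strictly semistable, and all other curves are stable. As consequences, we find all smooth curves in the stable base locus of $(7+6/g)\lambda-\delta$, and we prove the slope inequality $K_f^2\geq(5-6/g)\chi_f$ for all fibrations whose general fiber is not one of these covers.
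\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Alper, Fedorchuk and Smyth \cite{AFS-even,AFS} proved that the $m^{th}$ Hilbert point of a general canonical curve is semistable for all $m\geq2$. They asked what happens for special curves, and found that bielliptic curves can be non-semistable. To use the resulting quotients in the Hassett--Keel program, one has to know which smooth curves they contain. We answer this question in large genus for $m=2$, the case in which the polarization has the smallest slope.

Let $\pi\colon C\to B$ be a triple cover of smooth curves, with Tschirnhausen bundle $E=(\pi_*\O_C/\O_B)^\vee$. The \emph{Maroni invariant} of $\pi$ is
\[
M(\pi)=\max\{2\deg L-\deg E : L\subset E \text{ a line subbundle}\}.
\]
We call a smooth curve of genus $g$ \emph{exceptional} if, for some $h\geq0$, it admits
\begin{enumerate}
\item[(i)] a map of degree $2$ to a curve of genus $h$, with $g>5h$; or
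\item[(ii)] a map $\pi$ of degree $3$ to a curve of genus $h$, with $M(\pi)>9h$.
\end{enumerate}

\begin{theorem}[Main Result]\label{T:main}
There is a constant $g_0$ such that the second Hilbert point of a smooth canonical curve $C$ of genus $g\geq g_0$ is
\begin{enumerate}
\item non-semistable if $C$ is exceptional;
\item strictly semistable if $C$ is trigonal with Maroni invariant $0$;
\item stable in all other cases.
\end{enumerate}
\end{theorem}

The closest earlier work is that of Fedorchuk and Jensen \cite{FJ}. They proved semistability for canonical curves lying on no quadric of rank $3$, a hypothesis that excludes every curve of gonality at most $(g+1)/2$. They also settled the trigonal and bielliptic cases; in particular, part (2) is \cite[Corollary 3.2]{FJ}. Neither \cite{AFS} nor \cite{FJ} proves stability of a canonical curve, even a general one.

Part (1) holds for all $g\geq7$. For part (3) our constant is explicit but enormous: $g_0=5^{100000}$ works. Only Lemma \ref{L:repair} needs a genus of this size. We do not classify the curves of smaller genus, where the answer can differ: plane quintics and bielliptic curves of genus $6$ are strictly semistable \cite{FJ}.

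By Petri's theorem, the curves in (3) are cut out by their quadrics. They therefore form an open subset of $M_g$ that maps injectively to the GIT quotient of second Hilbert points, and this quotient is a birational model of $M_g$, as expected in \cite{FJ}. Its natural polarization on $\Mg$ is
\[
D=\Bigl(7+\frac6g\Bigr)\lambda-\delta,
\]
which is proportional to $K_{\Mg}+\alpha\delta$ for $\alpha=(g+12)/(7g+6)$. For this log canonical divisor we obtain the following.

\begin{theorem}[Base locus]\label{T:base}
For $g\geq g_0$, a smooth curve lies in the stable base locus of $D$ if and only if it is exceptional.
\end{theorem}

\begin{corollary}[Slope inequality]\label{C:slope}
Let $f\colon S\to T$ be a relatively minimal fibered surface of genus $g\geq g_0$. If some smooth fiber is not exceptional, then
\[
K_f^2\geq\Bigl(5-\frac6g\Bigr)\chi_f .
\]
\end{corollary}

For even $g$, pencils of trigonal curves on $\PP^1\times\PP^1$ attain this bound. For arbitrary fibrations the optimal coefficient is $4-4/g$ \cite{CH,Xiao}, and for double covers with $g>4h$ it is $4(g-1)/(g-h)$ \cite{CS}. The coefficient $5-6/g$ was known for trigonal fibers of Maroni invariant $0$ \cite{Stankova,BS} and for fibers lying on no quadric of rank $3$ \cite{FJ}. A stronger bound holds for odd genus and maximal Clifford index \cite{Konno}.

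We prove stability by constructing monomial bases of $\HH^0(C,K_C^2)$ for an arbitrary flag in $\HH^0(C,K_C)$. From \cite{AFS-even} we take the idea of averaging a basis that uses the variables evenly against bases that use a few variables very often. Castelnuovo's bounds for products of linear series provide the monomials; Lu and Zuo \cite{LZ} used such bounds along a Harder--Narasimhan filtration to estimate slopes. These bounds fall short when a large member of the flag factors through another curve or maps $C$ to a scroll. In that situation we write differentials as polynomials over a subfield of $\CC(C)$. If the subfield has index at least $4$, an inequality of Brunn--Minkowski type makes up the loss. For index $2$ and $3$, an exact count produces the thresholds $5h$ and $9h$.

Section \ref{S:products} collects the facts about linear series that we need. Section \ref{S:bases} constructs the monomial bases and proves part (3) of Theorem \ref{T:main}. Section \ref{S:unstable} treats exceptional curves and completes the proofs of the three statements above.

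The ground field is $\CC$.

\section{Products of linear series}\label{S:products}

Let $X$ and $Y$ be non-zero finite-dimensional subspaces of the function field $F$ of a curve. We write $XY$ for the span of the products, and $\CC\langle X\rangle$ for the field generated by the ratios of non-zero elements of $X$. We say that $X$ \emph{generates} $F$ if $\CC\langle X\rangle=F$. The first lemma is classical.

\begin{lemma}\label{L:product}
Suppose that $F$ has genus $h$, $\dim X=a$ and $\dim Y=b$.
\begin{enumerate}
\item We have $\dim XY\geq a+b-1$.
\item If $X$ generates $F$, then $\dim XY\geq a+b-1+\min(h,a-2,b-1)$.
\item If $X$ generates $F$ and $Y$ does not, then $\dim XY\geq a+2b-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compare orders of vanishing at a point.

For (2), let $\Gamma$ be the moving part of the divisor of a general $s\in X$. By Clifford's theorem and Riemann--Roch, $\deg\Gamma\geq\min(2a-2,a-1+h)$. The restriction $X|_\Gamma$ has dimension $a-1$. Since $\Gamma$ contains $a-1$ general points, $Y|_\Gamma$ has dimension $b'\geq\min(b,a-1)$. The monodromy group of $\Gamma$ is the full symmetric group \cite[III.1]{ACGH}. Hence any $a-1$ points of $\Gamma$ impose independent conditions on $X$, and any $b'$ points do so on $Y$. Multiplying functions that vanish on complementary subsets gives $\dim XY|_\Gamma\geq\min(\deg\Gamma,a+b'-2)$. The kernel of the restriction contains $sY$, and (2) follows.

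For (3), rescale so that $1\in X$ and $1\in Y$, and put $F'=\CC\langle Y\rangle$. Choose an $F'$-linear map $\theta\colon F\to F'$ that vanishes on $F'$ but not on $X$. Let $X'=X\cap F'$ and $X''=X\cap\ker\theta$. Filtering $XY$ by $F'\subset\ker\theta\subset F$ gives
\[
\dim XY\geq\dim X'Y+\dim X''/X'+\dim\theta(X)Y\geq a+2b-2.\qedhere
\]
\end{proof}

Let $\pi\colon C\to B$ be a cover, where $C$ has genus $g$ and $B$ has genus $h$. The trace $\Tr$ of rational differentials is $\CC(B)$-linear and maps $\HH^0(C,K_C)$ onto $\HH^0(B,K_B)$. Therefore:
\begin{equation}\label{E:trace}
\begin{gathered}
\text{a $\CC(B)$-line containing more than $h$ independent}\\
\text{holomorphic differentials lies in $\ker\Tr$.}
\end{gathered}
\end{equation}

If $\pi$ has degree $3$, then $C$ is the divisor in $\PP E$ defined by a section of $\Sym^3E\otimes\det E^{-1}$, its canonical bundle is the restriction of $\O(1)\otimes K_B$, and the kernel of $\Tr\colon\pi_*K_C\to K_B$ is $K_B\otimes E$ \cite{Miranda,CE}. Let $L_1\subset E$ be a line subbundle with quotient $L_2$, and put $l_i=\deg L_i$. Since $C$ contains no section of $\PP E$, its equation has non-zero image in $L_2^2\otimes L_1^{-1}$. Thus
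\begin{equation}\label{E:triple}
l_1+l_2=g+2-3h,\qquad l_1\leq2l_2 .
\end{equation}

\emph{Until the end of Section \ref{S:bases}, $C$ is a smooth curve of genus $g\geq g_0$ that is neither exceptional nor trigonal.} Put $\KK=\CC(C)$ and $V=\HH^0(C,K_C)$. Dividing by a non-zero differential, we regard $V$ as a subspace of $\KK$. By Noether's theorem, $V^2=\HH^0(C,K_C^2)$ has dimension $3g-3$.

A \emph{plane} is a subspace $P=Fs+Fs'\subset\KK$, where $F\supset\CC$ is a subfield of finite index at least $4$ and $\KK=F(s'/s)$.

\begin{lemma}\label{L:subspaces}
Let $W\subset V$ be a subspace of dimension $t$.
\begin{enumerate}
\item If $W$ does not generate $\KK$, then $t\leq4g/5$.
\item If $W$ generates $\KK$, $7\leq t\leq g-1$ and $\dim W^2\leq3t-3$, then $W$ lies in a plane.
\item If $W$ lies in a plane, then $t\leq5g/6+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\CC\langle W\rangle$ has index at least $3$, then $3(t-1)\leq2g-2$. If it has index $2$ and genus $h$, then $g/5\leq h\leq(g+1)/2$, and $t\leq\max(h,g-h)$ by \eqref{E:trace}.

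(2) This is Castelnuovo's argument \cite[III.2]{ACGH}. The image $C'\subset\PP^{t-1}$ of $C$ has degree at least $2t-1$ by Clifford's theorem. A general hyperplane section $\Gamma\subset\PP^{t-2}$ imposes at least $2t-3$ conditions on quadrics, and at most $\dim W^2-t$. So it imposes exactly $2t-3$, and every quadric through $\Gamma$ extends to a quadric through $C'$. By Castelnuovo's lemma, the quadrics through $\Gamma$ cut out a rational normal curve. Hence $C'$ lies on an irreducible surface of degree $t-2$. As $t\geq7$, this surface is a rational normal scroll, possibly a cone \cite{EH}. If $\tau$ is the parameter of its ruling, then $W\subset\CC(\tau)s+\CC(\tau)s'$ for some $s,s'$. The function $\tau$ has degree at least $4$ on $C$, so this is a plane.

(3) We first show that every effective divisor $A$ of degree $g-1$ satisfies $r:=h^0(A)-1\leq g/3$. If $\HH^0(A)$ generates $\KK$, Lemma \ref{L:product}(2) gives $3r\leq h^0(2A)\leq g$. If it generates a field of index at least $3$, then $3r\leq g-1$. If the index is $2$, it comes from a series of degree at most $(g-1)/2$ on a curve of genus $h\geq g/5$, and so $r\leq\max(g/4,\,g/2-h)\leq g/3$.

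Now let $W\subset Fs+Fs'$. Take $A$ to consist of $g-1$ distinct points contained in at most $(g+2)/4$ general fibers of the cover defined by $F$. Then $\dim W|_A\leq g/2+1$, whereas $\dim V|_A=g-h^0(A)\geq2g/3-1$. Hence $\dim V/W\geq g/6-2$.
\end{proof}

\section{Monomial bases and stability}\label{S:bases}

Fix a complete flag $V_1\subset\dots\subset V_g=V$. A basis $x_1,\dots,x_g$ is \emph{adapted} to the flag if $x_1,\dots,x_t$ span $V_t$ for all $t$. We always normalize the inclusion $V\subset\KK$ so that $x_1=1$. An \emph{independent set} is a set of monomials $x_ix_j$ that are linearly independent in $V^2$. Its \emph{count at level $t$}, written $c_t$, is the total number of occurrences of $x_1,\dots,x_t$ in these monomials, a square contributing two occurrences.

We will choose independent sets at random, and then $c_t$ denotes the expected count. The \emph{excess} at level $t$ is $c_t-(6-6/g)t$. We call the flag \emph{positive} if, for some adapted basis, there is a random independent set with positive excess at each of the levels $1,\dots,g-1$.

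\begin{lemma}\label{L:key}
Every complete flag in $V$ is positive.
\end{lemma}

\begin{theorem}\label{T:stable}
A smooth curve of genus $g\geq g_0$ that is neither exceptional nor trigonal has a stable second Hilbert point.
\end{theorem}

\begin{proof}
By the Hilbert--Mumford criterion \cite[Section 2]{AFS}, we must find a monomial basis of $V^2$ of negative weight for each non-trivial one-parameter subgroup of $\SL(V)$. Let $\rho_1\leq\dots\leq\rho_g$ be its weights, and take the flag defined by a corresponding basis of eigenvectors. The least weight of a monomial basis is determined by the subspaces $\sum_{\rho_i+\rho_j\leq c}V_iV_j$. So we may use any adapted basis, giving $x_i$ the weight $\rho_i$.

Enlarge the random independent set of Lemma \ref{L:key} to a basis, which does not decrease any count. Since $\sum\rho_i=0$ and $c_g=6g-6$, its expected weight is
\[
-\sum_{t=1}^{g-1}(\rho_{t+1}-\rho_t)\bigl(c_t-(6-6/g)t\bigr)<0 .\qedhere
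\]
\end{proof}

The rest of this section proves Lemma \ref{L:key}.

\subsection{Four constructions}
For a space $X$ with an ordered basis, $X_i$ denotes the span of the first $i$ vectors. Put $d_t=\dim V_t^2$.

\subsubsection*{Extension}
An independent set in $x_1,\dots,x_\ell$ can be extended to a basis of $V_\ell^2$, then to a basis of $V_{\ell+1}^2$, and so on. Step $k>\ell$ adds $d_k-d_{k-1}$ distinct monomials $x_kx_i$ with $i\leq k$, and for $t<k$ at most $k-t$ of them have $i>t$. For $t\geq\ell$ we obtain, whenever the terms are defined,
\begin{equation}\label{E:extension}
c_t\geq2d_t,\qquad c_t\geq d_t+d_{t+1}-1,\qquad c_t\geq d_t+d_{t+2}-3 .
\end{equation}
The same applies to any space with an ordered basis.

\subsubsection*{Exchange}
We can insert $q$ independent monomials into an independent set at the cost of removing at most $q$ of its elements. The removal lowers each count by at most $2q$.

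\subsubsection*{Paths}
Let $X$ and $Y$ have ordered bases of sizes $a$ and $b$. A set of monomials in $XY$ has counts $c^X_i$ and $c^Y_j$ for the two factors; if $X=Y$, we add them. Take a lattice path from $(1,1)$ to $(a,b)$, each step of which increases one coordinate by $1$. The spaces $X_iY_j$ increase along the path, and a monomial basis compatible with this chain satisfies
\begin{equation}\label{E:path}
c^X_i\geq\dim X_iY_j\quad\text{and}\quad c^Y_j\geq\dim X_iY_j\qquad\text{for every $(i,j)$ on the path.}
\end{equation}
We may also start at $(i_0,j_0)$ with a given basis of $X_{i_0}Y_{j_0}$. On a uniformly random path from $(i_0,j_0)$ to $(a,b)$, the vertical steps are on average equally distributed among the columns. So the expected largest $j$ with $(i,j)$ on the path is
\begin{equation}\label{E:random}
b-\frac{(b-j_0)(a-i)}{a-i_0+1}\qquad(i_0\leq i\leq a).
\end{equation}

\subsubsection*{Rows}
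Suppose that $\KK=F(y)$ has degree $n$ over $F$, and put $P_r=F+Fy+\dots+Fy^r$ for $r\leq n-1$. Choose the adapted basis so that each $V\cap P_r$ is spanned by some of its vectors; any two flags admit such a common basis. Write each $x_i$ as a polynomial in $y$ of degree less than $n$. The leading coefficients of those among $x_1,\dots,x_\ell$ that have degree $r$ form an ordered basis of a subspace $U_r\subset F$. We call it \emph{row $r$} of $V_\ell$.

Leading coefficients multiply as long as the degrees add up to at most $n-1$. Suppose that for each $k\leq n-1$ we pick monomials from the products $U_rU_{k-r}$ that are linearly independent in $F$. Then together they form an independent set. If the rows of $V_t$ have dimensions $i_0,i_1,\dots$, its count at level $t$ is the sum over $r$ of the count of $U_r$ at level $i_r$. The same holds for excesses, if the excess of a row at level $i$ is defined as its count minus $(6-6/g)i$.

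\medskip
Define $\varphi(r)=4r/g$ for $0\leq r<\lfloor g/2\rfloor$, and $\varphi(r)=0$ for larger $r$. Thus $0\leq\varphi\leq2$.

\begin{lemma}\label{L:square}
Let $X$ have an ordered basis of size $a$ and generate a field $F$ of genus $h\geq1$. Let $k_0$ be the least index for which $X_{k_0}$ generates $F$. There is a random monomial basis of $X^2$ with $c_1\geq4$ and
\begin{align*}
c_i&\geq5i-2 &&\text{for } i<k_0,\\
c_i&\geq4i-2+2\min(h,i-2) &&\text{for } i\geq k_0,\\
c_i&\geq4i-2+2h+\varphi(a-i) &&\text{for } i\geq\max(k_0,h+2).
\end{align*}
In particular, $c_i\geq4i$ for all $i$, and $c_i\geq4i-2+\min(i,2h)$ for $i\geq4$.
\end{lemma}

\begin{proof}
Denote the basis by $\xi_1,\dots,\xi_a$. Note that $k_0\geq3$, since $h\geq1$. Build a basis of $X^2$ by extension from $\xi_1^2$. At step $k_0$ include all $\xi_{k_0}\xi_i$ with $i<k_0$. These are independent modulo $X_{k_0-1}^2$, because $\xi_{k_0}/\xi_1\notin\CC\langle X_{k_0-1}\rangle$. The basis contains $\xi_1^2$, $\xi_1\xi_2$ and $\xi_1\xi_{k_0}$, so $c_1\geq4$. Lemma \ref{L:product} gives the first two displayed inequalities.

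For the third we may assume $a\geq h+2$. Put
\[
k=\max(k_0,\ h+2,\ a-\lfloor g/2\rfloor+1),\qquad N=a-k+1\leq g/2 .
\]
Only the levels $k\leq i<a$ need improvement. At these levels \eqref{E:extension} gives $c_i\geq4i-1+2h$. Form a second basis by keeping the monomials chosen for $X_k^2$ and following the path $(k,k)\to(k,a)\to(a,a)$. It satisfies the same estimates as before for $i<k$, and for $i\geq k$ it has
\[
c_i\geq\dim X_kX_i+\dim X_iX_a\geq2i+k+a-2+2h .
\]
Use the second basis with probability $1/N$, and the first otherwise. For $k\leq i\leq a$ the expected count is at least $4i-2+2h+2(a-i)/N$, which suffices.
\end{proof}

\subsection{Thin levels}
Call a level $t\leq g-1$ \emph{thin} if $d_t\leq3t-3$. By Lemma \ref{L:subspaces}, the levels $g-2$ and $g-1$ are not thin. Put $J=2000$. The next lemma allows us to ignore the first $J$ levels, and to lose one occurrence at each of the others.

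\begin{lemma}\label{L:repair}
Let $1\leq\ell\leq g$. Suppose that no level $t\geq\max(\ell,J)$ is thin, and that there is a random independent set in $x_1,\dots,x_\ell$ with $c_t\geq6t-1$ for $J\leq t<\ell$. Then the flag is positive.
\end{lemma}

\begin{proof}
By \eqref{E:extension}, extension gives a random basis $\mathcal B$ with $c_t\geq6t-1$ for $J\leq t\leq g-3$, and with
\begin{equation}\label{E:last}
c_t\geq6t-3>(6-6/g)t\qquad\text{for } t=g-2,\ g-1 .
\end{equation}

Next, follow the path $(1,1)\to(1,g-2)\to(g-2,g-2)$ in $V_{g-2}V_{g-2}$ and extend the result to a basis $\mathcal B_0$. It satisfies \eqref{E:last}. Since $V_{g-2}$ generates $\KK$, Lemma \ref{L:product}(2) gives
\[
c_t\geq t+\dim V_tV_{g-2}\geq g+3t-4\qquad\text{for } t\leq g-3 .
\]

Finally, for $1\leq r\leq48J$, let $\mathcal B_r$ be obtained from $\mathcal B$ by exchange, inserting the monomials $x_1x_i$ with $i\leq5^r$. Here we use $g-3\geq5^{48J}$. At levels $t\geq5^r$ the counts do not decrease, and at levels $t<5^r$ they are at least $5^r+t$.

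Use $\mathcal B_0$ with probability $2/g$, each $\mathcal B_r$ with probability $1/(8\cdot5^r)$, and $\mathcal B$ otherwise. Then \eqref{E:last} still holds. For $t<J$, the bases $\mathcal B_r$ alone give $c_t\geq48J/8>6t$. Let $J\leq t\leq g-3$. The count of $\mathcal B_r$ can be less than $6t-1$ only if $t<5^r<5t$. This happens for at most one $r$, and the shortfall is then at most $4\cdot5^r$. Therefore
\[
c_t\geq6t-1+\frac2g(g-3t-3)-\frac12=\Bigl(6-\frac6g\Bigr)t+\frac12-\frac6g .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{L:key}}
If no level $t\geq J$ is thin, apply Lemma \ref{L:repair} with $\ell=1$. Otherwise let $t_0\geq J$ be the last thin level. If $V_{t_0}$ generates $\KK$, it lies in a plane by Lemma \ref{L:subspaces}(2). If it does not, let $e\geq t_0$ be the last level at which $V_e$ does not generate $\KK$, and put $F=\CC\langle V_e\rangle$. Then $V_e\subset F$ and $\KK=F(x_{e+1})$. When $[\KK:F]\geq4$, the space $V_{e+1}$ lies in the plane $F+Fx_{e+1}$. So three cases remain:
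\begin{enumerate}
\item[(A)] for some $s\geq t_0$, the space $V_s$ generates $\KK$ and lies in a plane $P$;
\item[(B)] $[\KK:F]=2$;
\item[(C)] $[\KK:F]=3$.
\end{enumerate}
In (B) and (C) we write $F=\CC(B)$ and let $h$ be the genus of $B$. In these cases $e\geq J$, and no level above $e$ is thin.

\begin{proof}[Proof of Lemma \ref{L:key} in case (A)]
Since $1\in P$, we can write $P=F+Fy$, where $\KK=F(y)$ has degree at least $4$ over $F$. We use rows with respect to $y$, so that $P=P_1$. Let $z>s$ be the first index with $x_z\notin P$. It exists by Lemma \ref{L:subspaces}(3).

\smallskip
\emph{Step 1.} Let $\ell\geq z$, let $U_r$ be the rows of $V_\ell$, and put
\[
m=\max\Bigl(\dim U_2,\ \sum_{r\geq3}\dim U_r\Bigr)\geq1 .
\]
We claim that there is a random independent set in $x_1,\dots,x_\ell$ with
\begin{equation}\label{E:plane}
c_t\geq6\dim(V_t\cap P)+\frac{m-1}4-6\qquad\text{for all } t\leq\ell .
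\end{equation}

Give the variables arbitrary weights $w_1\geq\dots\geq w_\ell\geq w_{\ell+1}=0$. A set of monomials then has weight $\sum_tc_t(w_t-w_{t+1})$. Let $\sigma$ and $\tau$ be the total weights of $U_0$ and $U_1$, and let $a,b\geq1$ be their dimensions. The largest weight in $U_0$ is $w_1$; let $\beta$ be the largest weight in $U_1$. The count vectors of random independent sets form a convex polytope. By the separating hyperplane theorem, it suffices to find, for each choice of weights, an independent set of weight at least
\begin{equation}\label{E:target}
6\sigma+6\tau+\Bigl(\frac{m-1}4-6\Bigr)w_1 .
\end{equation}

Write $[XY]$ for the largest weight of a monomial basis of the product of two non-zero rows. Let $w(X)$ and $w_{\max}(X)$ be the total and the largest weight of $X$. Apply \eqref{E:path} and Lemma \ref{L:product}(1), first to the path through $(1,\dim Y)$ and then to a uniformly random path. This gives
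\begin{align}
[XY]&\geq w(X)+w(Y)+(\dim Y-1)\,w_{\max}(X),\label{E:corner}\\
[XY]&\geq(\dim X+\dim Y-1)\Bigl(\frac{w(X)}{\dim X}+\frac{w(Y)}{\dim Y}\Bigr).\label{E:mean}
\end{align}
By \eqref{E:mean} and the inequality $b\sigma/a+a\tau/b\geq2\sqrt{\sigma\tau}$,
\[
[U_0U_0]\geq4\sigma-2w_1,\quad[U_1U_1]\geq4\tau-2w_1,\quad[U_0U_1]\geq\sigma+\tau+2\sqrt{\sigma\tau}-2w_1 .
\]

Suppose that $m=\sum_{r\geq3}\dim U_r$. Use $U_0U_0$, $U_0U_1$, $U_1U_1$, and the non-zero products $U_0U_r$ with $r\geq3$. By \eqref{E:corner} and $bw_1\geq\tau$, we have $[U_0U_1]\geq\sigma+2\tau-w_1$. Since $\sigma\geq w_1$, the products $U_0U_r$ contribute at least $\sigma+(m-1)w_1$ in all. The total is at least $6\sigma+6\tau+(m-6)w_1$.

Suppose that $m=\dim U_2$ and $\beta\geq w_1/4$. Use $U_0U_0$, $U_0U_1$, the heavier of $U_1U_1$ and $U_0U_2$, and $U_1U_2$. The last product is available because $[\KK:F]\geq4$. The total is at least
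\[
5\sigma+2\tau+2\sqrt{\sigma\tau}+\max(\sigma,4\tau)-6w_1+(m-1)\beta .
\]
This is at least \eqref{E:target}, because $2\sqrt{\sigma\tau}\geq\min(\sigma,4\tau)$.

Suppose that $m=\dim U_2$ and $\beta<w_1/4$. Then $bw_1\geq4\tau$, so \eqref{E:corner} gives $[U_0U_1]\geq\sigma+5\tau-w_1$. The products $U_0U_0$, $U_0U_1$, $U_0U_2$ and $U_1U_2$ give at least $6\sigma+6\tau+(m-4)w_1$. This proves \eqref{E:plane}.

\smallskip
\emph{Step 2.} Let $t\geq z$, $W=V_t\cap P$ and $u=\dim W$. We claim that
\begin{equation}\label{E:ten-thirds}
d_t\geq\tfrac{10}3u-3 .
\end{equation}
The space $W$ generates $\KK$, so $W^2\subset P_2$ has dimension at least $3u-3$. Consider the $F$-linear map $P\to\KK/P_2$ given by multiplication by $x_z$. It is non-zero, because $x_z\notin P_1$ and $y^3\notin P_2$. Let $u_0$ be the dimension of the intersection of its kernel with $W$. Then $d_t\geq3u-3+u-u_0$, which proves the claim if $u_0\leq2u/3$.

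Otherwise the kernel is a line $Fv$. Write $v^{-1}P=F+Fy'$. With respect to $y'$, the space $v^{-1}(W+\CC x_z)$ has rows $U'_0,U'_1,U'_2$ of dimensions $u_0$, $u-u_0\geq1$ and $1$. The products $U'_0U'_0$, $U'_0U'_1$, $U'_0U'_2$ and $U'_1U'_2$ give $d_t\geq2u+2u_0-2$, and the claim follows again.

\smallskip
\emph{Step 3.} Let $\ell$ be the first index with $\dim V_\ell/(V_\ell\cap P)=100$. It exists by Lemma \ref{L:subspaces}(3). Here $m\geq50$, so \eqref{E:plane} gives a random set with $c_t\geq6\dim(V_t\cap P)+6$ for $t\leq\ell$. Applying \eqref{E:plane} to $V_z$ and extending gives a second random set. It has $c_t\geq6t-6$ for $t<z$, and $c_t\geq2d_t$ for $z\leq t\leq\ell$.

Use each with probability $1/2$. For $t<z$ we get $c_t\geq6t$. For $z\leq t<\ell$, inequality \eqref{E:ten-thirds} gives $c_t\geq\frac{19}3(t-99)$, which exceeds $6t$ when $t\geq J$. Lemma \ref{L:repair} now applies.
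\end{proof}

\begin{proof}[Proof of Lemma \ref{L:key} in case (B)]
Since $C$ is not exceptional, $g\leq5h$. By \eqref{E:trace}, $\dim V\cap F\leq\max(h,g-h)\leq4h$.

\subsubsection*{Case $e\leq2h$:}
Let $\ell$ be the first index with $\dim V_\ell/(V_\ell\cap F)=5$. Let $X$ and $Y$ be rows $0$ and $1$ of $V_\ell$, of dimensions $a\leq4h$ and $5$. In $X^2$ use Lemma \ref{L:square}. In $XY$ use the path through $(1,5)$ with probability $1/4$, and the path through $(a,1)$ otherwise. The product $XY$ then has $c^X_i\geq i+1$ and $c^Y_j\geq3a/4$.

For $J\leq t\leq e$ we get $c_t\geq(5t-2)+(t+1)=6t-1$. For $e<t<\ell$, put $i=\dim V_t\cap F$, so that $\max(J,t-4)\leq i\leq a\leq4h$. Then
\[
c_t\geq4i-2+\frac i2+(i+1)+\frac{3i}4=6i-1+\frac i4\geq6t-1 .
\]
Lemma \ref{L:repair} applies.

\subsubsection*{Case $e>2h$:}
Let $X$ and $Y$ be rows $0$ and $1$ of $V$. By \eqref{E:trace}, their dimensions are $a=g-h$ and $h$. In particular $g>3h$, so
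\[
\Delta:=5h-g+2-\frac{6h}g>0 .
\]
In $X^2$ use Lemma \ref{L:square}, and put $L=\max(k_0,h+2)\leq e$. In $XY$ consider the path that passes from $j$ to $j+1$ in the column $s_j=\max(L,\,a-3(h-j))$. With probability $1/2$ use this path. With probability $1/2$ use the path obtained by replacing $s_1,\dots,s_6$ by $1$. For $i\geq L$, Lemma \ref{L:product}(2) gives $\dim X_iY_j\geq i+2j-2$.

At a level $i<L$, the count of $X$ is at least $(5i-3)+(i+3)=6i$. For $i\geq L$, both paths contain a point $(i,j)$ with $j\geq h-(a-i)/3$. The count of $X$ is then at least
\[
(4i-2+2h)+\Bigl(i+2h-2-\frac23(a-i)\Bigr),
\]
so its excess is at least $\Delta+(a-i)(1/3-6/g)$.

At a level $1\leq j\leq6$, the count of $Y$ is at least $L/2\geq6j$. For $7\leq j\leq h$ it is at least $a-3(h-j)+2j-2$, so the excess is at least $-\Delta+(h-j)(1-6/g)$.

Let the rows of $V_t$ have dimensions $(i,j)$, where $1\leq t<g$. If $j=0$, the excess at level $t$ is that of $X$, which is positive. If $j>0$, then $i\geq e\geq L$. The two excesses are at least $\Delta$ and $-\Delta$, and one inequality is strict because $(i,j)\neq(a,h)$. So the flag is positive.
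\end{proof}

\begin{proof}[Proof of Lemma \ref{L:key} in case (C)]
Since $C$ is neither trigonal nor exceptional, $h\geq1$ and the cover has Maroni invariant at most $9h$.

\subsubsection*{Case $e\leq5h$:}
Here $h\geq400$. Take rows with respect to $y=x_{e+1}$. Three points impose independent conditions on $V$, because $C$ is not trigonal. Applied to a general fiber over $B$, this shows that $V\not\subset P_1$. Let $\ell$ be the first index with $x_\ell\notin P_1$, and let $X$ and $Y$ be rows $0$ and $1$ of $V_\ell$. Put $q=\max(1,e-2h+1)$, so that $q\leq\min(e,3h+1)$.

In $X^2$ use Lemma \ref{L:square}. In $XY$ use the path from $(1,1)$ to $(e,1)$ that continues through the row dimensions $(i,j)$ of $V_{e+1},\dots,V_{\ell-1}$. In $Y^2$ take a basis obtained by extension, which has $c_j\geq4j-2$. Insert into it, by exchange, the monomials $x_\ell x_1,\dots,x_\ell x_q$, which also have degree $2$ in $y$.

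For $J\leq t\leq e$ we obtain
\[
c_t\geq4t-2+\min(t,2h)+t+\min(t,q)\geq6t-1 .
\]
Let $e<t<\ell$, with row dimensions $i\geq e$ and $j\geq1$. Adding the contributions gives
\[
c_t\geq6t-6+2\min(h,i-2)+2\min(h,i-2,j-1)+q-\min(4j-2,2q).
\]
If $q=1$, this is at least $6t-1$. If $q>1$, then $i-2\geq h$. For $j>h$ we then get $c_t\geq6t-6+4h-q\geq6t-7+h$. For $j\leq h$ we use $\min(4j-2,2q)\leq2j-1+q$ and get $c_t\geq6t-7+2h$. So Lemma \ref{L:repair} applies.

\subsubsection*{Case $e>5h$:}
By \eqref{E:trace}, the line $F$ lies in $\ker\Tr$. Choose $y$ with $P_1=\ker\Tr$, and let $X,Y,Z$ be rows $0,1,2$ of $V$. Then $\dim Z=h$, and $X=\HH^0(K_B\otimes L_1)$ for a line subbundle $L_1\subset E$. This series is non-special, since $\dim X>h$. Hence $Y\cong\HH^0(K_B\otimes L_2)$, where $L_2=E/L_1$. Put
\[
a=\dim X=h-1+l_1,\qquad b=\dim Y=h-1+l_2,\qquad\mu=a-b\leq9h .
\]
Note that $a+b=g-h$. From $a\geq5h+1$ and \eqref{E:triple} we get $l_2\geq2h+1$, $b\geq3h$ and $g\geq9h+1$. In particular $K_B\otimes L_2$ is very ample, so $Y$ generates $F$. Set
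\[
p=\frac{9h}g<1,\qquad\Delta=9h-\mu+\frac{3\mu-12h}g=\frac{15h}g+(9h-\mu)\Bigl(1-\frac3g\Bigr)\geq\frac{15h}g .
\]
Let $L=\max(k_0,5h+1)\leq e$, where $k_0$ is the index attached to $X$ in Lemma \ref{L:square}. We choose monomials in each degree in $y$.

\smallskip
\emph{Degree $0$.} Use Lemma \ref{L:square} in $X^2$.

\smallskip
\emph{Degree $1$.} Put $i_0=\max(L,h+1+\mu)$, $j_0=i_0-\mu\geq h+1$, and
\[
N=a-i_0+1=b-j_0+1\geq1 .
\]
Either $i_0=L$ or $j_0=h+1$. In $XY$ follow the straight segments
\[
(1,1)\to(L,1)\to(L,h+1)\to(i_0,j_0),
\]
and then a uniformly random path to $(a,b)$. For $i\geq L$ and $j\geq h+1$ we have $\dim X_iY_j\geq i+j-1+h$. Writing $\psi(r)=\max(r/N,\,r-N+1)$, we deduce from \eqref{E:path} and \eqref{E:random} that
\begin{equation}\label{E:degree-one}
\begin{aligned}
c^X_i&\geq2i-\mu+h-1+\psi(a-i)&&\text{for } i\geq L,\\
c^Y_j&\geq2j+\mu+h-1+\psi(b-j)&&\text{for } j\geq h+1 .
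\end{aligned}
\end{equation}
Moreover $c^X_i\geq i$ for all $i$, and $c^Y_j\geq L+2j-2\geq6j$ for $1\leq j\leq h$.

\smallskip
\emph{Degree $2$.} Let $m=5h$ with probability $p$, and $m=5h+1$ otherwise. Take the $m$ monomials of $X_mZ_1$. For each $k=2,\dots,h$, add one monomial of $X_mZ_k$ independent of those already chosen, as Lemma \ref{L:product}(1) permits. This set has expected size $6h-p$, and its counts satisfy
\[
c^X_i\geq\min(i,5h),\qquad c^X_i=6h-p\ \text{ for } i\geq L,\qquad c^Z_k\geq5h+k-p .
\]
Insert it, by exchange, into the basis of $Y^2$ given by Lemma \ref{L:square}.

\smallskip
Before adding up the counts, we note that
\begin{equation}\label{E:phi-psi}
\varphi(r)+\psi(r)>6r/g\qquad\text{for } r\geq1 .
\end{equation}
Indeed, $2N=a+b+2-i_0-j_0\leq g-7h$. If $r<\lfloor g/2\rfloor$, then $\varphi(r)+\psi(r)\geq4r/g+r/N>6r/g$. Otherwise $r(1-6/g)>(g-7)/2\geq N$, and so $\psi(r)>r-N>6r/g$.

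\smallskip
\emph{The excess of $X$.} For $i\leq5h$ the count is at least $4i+i+i$. For $5h<i<L$ we have $i<k_0$, and the count is at least $(5i-2)+i+5h$. In both ranges the excess is positive. For $i\geq L$ the count is at least
\[
6i+9h-\mu-3-p+\varphi(a-i)+\psi(a-i).
\]
By $2a=g-h+\mu$ and \eqref{E:phi-psi}, the excess is at least $\Delta$, with strict inequality for $i<a$.

\smallskip
\emph{The excess of $Y$.} We claim that for $j\geq h+1$ the count is at least
\begin{equation}\label{E:Y-count}
6j+\mu-9h-3+2p+\varphi(b-j)+\psi(b-j).
\end{equation}
In view of \eqref{E:degree-one}, it is enough that the monomials of $Y^2$ remaining after the exchange contribute at least
\[
4j-2+2h+\varphi(b-j)-2(6h-p).
\]
For $j\leq2h$ this number is not positive. Lemma \ref{L:square} provides it for $j\geq2h+2$, and also for $j=2h+1$ if $Y_j$ generates $F$. If $j=2h+1$ and $Y_j$ does not generate $F$, that lemma falls short by at most $1$. But then Lemma \ref{L:product}(3) gives $\dim X_iY_j\geq i+j-1+2h$ for $i\geq L$, which improves \eqref{E:degree-one} by $h\geq1$. This proves \eqref{E:Y-count}.

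By $2b=g-h-\mu$ and \eqref{E:phi-psi}, the excess is at least $-\Delta+3h/g$, with strict inequality for $j<b$. This also holds for $1\leq j\leq h$, where the excess is positive.

\smallskip
\emph{The excess of $Z$.} At level $k\geq1$ it is at least $-3h/g+(h-k)(5-6/g)$.

\smallskip
Let the rows of $V_t$ have dimensions $(i,j,k)$, where $1\leq t<g$. If $j=k=0$, the excess at level $t$ is that of $X$, which is positive. Otherwise $i\geq e\geq L$. If $j>0$ and $k=0$, the excess is at least $3h/g$. If $j=0$ and $k>0$, it is at least $\Delta-3h/g>0$. If $j,k>0$, the three lower bounds $\Delta$, $-\Delta+3h/g$ and $-3h/g$ add up to $0$, and one of them is strict because $(i,j,k)\neq(a,b,h)$. So the flag is positive, and Lemma \ref{L:key} is proved.
\end{proof}

\section{Non-semistability results}\label{S:unstable}

For a family $f$ of stable curves, let $\lambda_2=c_1(f_*\omega_f^2)=13\lambda-\delta$. Then
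\[
D=\lambda_2-(6-6/g)\lambda .
\]
We recall the construction of Cornalba and Harris \cite{CH}; see also \cite[Section 5]{FJ}. Take an $\SL(g)$-invariant polynomial of degree $d>0$ in the Pl\"ucker coordinates of the second Hilbert point, with $d$ divisible by $g$. Evaluating it on the maximal minors of $\Sym^2f_*\omega_f\to f_*\omega_f^2$ gives a regular section of
\begin{equation}\label{E:section}
(\det f_*\omega_f^2)^{d}\otimes(\det f_*\omega_f)^{-d(6-6/g)} .
\end{equation}
Consequently a smooth curve with semistable second Hilbert point lies outside the stable base locus of $D$.

We now place every exceptional curve in a family on which $D$ is negative. The double cover families are of the kind used in \cite{CS}. For related families of trigonal curves, see \cite{Stankova,DP}.

\begin{prop}\label{P:families}
An exceptional curve $C$ of genus $g\geq7$ is a fiber of a family of stable curves over $\PP^1$ on which $D$ has negative degree. Hence $C$ lies in the stable base locus of $D$. If $C$ is not hyperelliptic, its second Hilbert point is non-semistable.
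\end{prop}

\begin{proof}
Let $B$ be the curve of genus $h$ in the definition of an exceptional curve.

\subsubsection*{Case of a double cover:}
The cover is given by a section $\sigma\in\HH^0(B,\eta^2)$, where $\deg\eta=g+1-2h$. Since $\deg\eta^2\geq2h+2$, the sections of $\eta^2$ have arbitrary $2$-jets at any point. Those with a zero of order at least $3$ therefore have codimension at least $2$. A general section of $\eta^2\boxtimes\O(2)$ on $B\times\PP^1$ that restricts to $\sigma$ over $0$ thus defines a family of nodal double covers. They are stable, because $K_B\otimes\eta$ is ample. We have
\begin{align*}
\deg\lambda&=h^0(K_B\otimes\eta)=g-h,\\
\deg\lambda_2&=2h^0(K_B^2\otimes\eta^2)+h^0(K_B^2\otimes\eta)=5g-h-4 .
\end{align*}
Hence $\deg D=5h-g+2-6h/g$. This is negative when $g>5h$ and $g\geq7$.

\subsubsection*{Case of a triple cover:}
Let $L_1\subset E$ compute the Maroni invariant $M=l_1-l_2>9h$. Since $M>2h-2$, we have $E=L_1\oplus L_2$. By \eqref{E:triple}, $l_2\geq M$ and $3l_2\geq g+2-3h\geq3M$. It follows that $g\geq30h+1$ and $l_2\geq2h+3$. In $\PP E$ the curve has an equation
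\[
\sigma_3u^3+\sigma_2u^2v+\sigma_1uv^2+\sigma_0v^3=0,
\]
where $\sigma_3,\sigma_2,\sigma_1,\sigma_0$ are sections of $L_1^2L_2^{-1}$, $L_1$, $L_2$, $L_2^2L_1^{-1}$, and $\sigma_0\neq0$.

Fix $\sigma_0$ and let $\sigma_1,\sigma_2,\sigma_3$ vary. Their bundles have degree at least $l_2$, so these sections have arbitrary $2$-jets at any point of $B$. At a point of $\PP E$ with $u\neq0$, the equation then has an arbitrary $2$-jet, and a singularity other than a node imposes four conditions. On the section $u=0$, a singularity can occur only over one of the finitely many multiple zeros of $\sigma_0$. There it requires $\sigma_1$ to vanish, and degeneracy of the Hessian is a second condition. So the curve is nodal for $(\sigma_1,\sigma_2,\sigma_3)$ outside a set of codimension at least $2$. It is then stable, because $K_B\otimes E$ is ample.

On $B\times\PP^1$, put $\mathcal E=(L_1\boxtimes\O(2))\oplus(L_2\boxtimes\O(1))$. In a section of $\Sym^3\mathcal E\otimes\det\mathcal E^{-1}$, the coefficient $\sigma_k$ has degree $k$ along $\PP^1$. A general section that restricts to the equation of $C$ over $0$ therefore defines a family of stable curves. The direct image of its relative dualizing sheaf on $B\times\PP^1$ is an extension of $K_B\boxtimes\O$ by $K_B\otimes\mathcal E$. The direct image of the square is $\Sym^2(K_B\otimes\mathcal E)$. Thus
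\begin{align*}
\deg\lambda&=2(h-1+l_1)+(h-1+l_2)=\tfrac12(3g-3h+M),\\
\deg\lambda_2&=4(3h-3+2l_1)+3(3h-3+l_1+l_2)+2(3h-3+2l_2)=9g-9+2M .
\end{align*}
Since $M\geq9h+1$ and $g\geq\max(7,30h+1)$, we conclude that
\[
\deg D=9h-M+\frac{3M-9h}g\leq-1+\frac{18h+3}g<0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:base} and of Corollary \ref{C:slope}]
The three parts of Theorem \ref{T:main} are Proposition \ref{P:families}, \cite[Corollary 3.2]{FJ} and Theorem \ref{T:stable}. Here we use that a trigonal curve is either exceptional or has Maroni invariant $0$.

In particular, every non-exceptional curve is semistable, so it lies outside the stable base locus of $D$. Together with Proposition \ref{P:families}, this gives Theorem \ref{T:base}.

In the situation of Corollary \ref{C:slope}, an invariant that does not vanish on the given fiber yields a non-zero section of \eqref{E:section} on $T$. For a relatively minimal fibration, $\deg f_*\omega_f=\chi_f$ and $\deg f_*\omega_f^2=K_f^2+\chi_f$. Hence $K_f^2+\chi_f\geq(6-6/g)\chi_f$.
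\end{proof}

\end{document}
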